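\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{thmintrod}{Theorem}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\G}{\mathbf G}
\newcommand{\Gt}{\widetilde{\mathbf G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ee}{\mathbf e}

\title[The Injectivity Radius of Arithmetic Orbifolds]{The Maximum Injectivity Radius\\ of Arithmetic Orbifolds in High Dimension}
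\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The smallest maximum injectivity radius of an arithmetic hyperbolic $n$-orbifold is $\frac12\log n+O(\log\log n)$. The lower bound holds outside an exponentially small part of the volume, and it grows linearly with the degree of the field of definition. Logarithmic growth also holds for all finite volume quaternionic hyperbolic orbifolds and for all finite volume higher rank orbifolds of orthogonal or symplectic type.
\end{abstract}
\maketitle

\section{Introduction}

Write $r_x$ for the injectivity radius of an orbifold $O$ at a point $x$, and $r(O)$ for its maximum. Let $\rho_n$ be the infimum of $r(O)$ over all arithmetic hyperbolic $n$-orbifolds, compact or not, orientable or not. In this article we determine the growth of $\rho_n$.

\begin{thmintrod}\label{A}
There are absolute constants $c,C>0$ with the following properties. If $O$ is an arithmetic hyperbolic $n$-orbifold whose field of definition has degree $d$, then
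$$r_x\geq \frac d2\log(cn)$$
for all $x$ outside a set of volume at most $e^{-nd}\vol(O)$. Moreover, for $n\geq3$,
$$\tfrac12\log n-C\leq\rho_n\leq\tfrac12\log n+2\log\log n+C.$$
\end{thmintrod}

In dimension two, Fanoni \cite{Fa} found the smallest value of $r(O)$ among orientable orbifolds. It is attained by the $(2,3,7)$ orbifold, which is arithmetic. Her motivation was to know how far apart one can keep the points of a free orbit of the automorphism group of a surface. Theorem \ref{A} answers this question asymptotically for arithmetic manifolds.

\begin{thmintrod}\label{B}
For large $n$, every arithmetic hyperbolic $n$-manifold $M$ has a point $x$ such that the balls of radius $\frac12\log(cn)$ around the points $\varphi(x)$, $\varphi\in\Isom(M)$, are embedded and pairwise disjoint. The factor $\frac12$ cannot be increased.
\end{thmintrod}

The lower bound makes no use of the real rank. It therefore applies to geometries in which every lattice is arithmetic.

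\begin{thmintrod}\label{C}
Let $X$ be the symmetric space of $\mathrm{Sp}(p,q)$ with $p,q\geq1$, of $\mathrm{SO}(p,q)$ with $p,q\geq2$, of $\mathrm{SO}^*(2l)$ or of $\mathrm{Sp}(2l,\R)$, scaled so that its smallest sectional curvature is $-1$. If $\dim X$ is large, every finite volume orbifold $O=\Gamma\backslash X$ satisfies $r_x\geq c\log\dim X$ outside a set of volume at most $e^{-\sqrt{\dim X}}\vol(O)$. Here $c>0$ is an absolute constant.
\end{thmintrod}

By the theorem of Kazhdan and Margulis \cite{KM}, the maximum injectivity radius has a positive lower bound for each symmetric space. The sharp bound for surfaces is due to Yamada \cite{Ya}. The published bounds for all hyperbolic $n$-manifolds, such as those of Martin \cite{Mt} and of Friedland and Hersonsky \cite{FH}, tend to zero with $n$. Gendulphe \cite{Ge} obtained a bound independent of $n$ for cusped manifolds. Philippe \cite{Ph} gave a bound for quaternionic hyperbolic manifolds and asked whether the optimal radius could grow with the dimension. Theorem \ref{C} shows that in finite volume it does.

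Arithmetic hyperbolic orbifolds of high dimension are known to have very large volume, by work of Belolipetsky and Emery (see \cite{Be}), but large volume alone does not produce a large embedded ball. For a \emph{fixed} symmetric space, the thin part of arithmetic quotients has been studied in \cite{7s}, by Fr\k{a}czyk \cite{Fr}, and by Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR1,FHR2}, who obtain radii that grow with $d$. The constants in those works depend on the space. We know of no earlier bound that grows with the dimension. Our method does not reach non-arithmetic real hyperbolic orbifolds, and we do not treat groups of type $A$.

The article is organized as follows. In section \ref{prelim} we attach a Euclidean lattice to a random point of the orbifold. In section \ref{short} we show that this lattice and its dual almost never have short vectors. In section \ref{small} we deduce that isometries with a large eigenspace move the point far. Section \ref{large} deals with the other isometries, by a counting argument and a random step at the prime $3$. The upper bound is proven in section \ref{upper}, Theorems \ref{A} and \ref{B} in section \ref{final}, and Theorem \ref{C} in the Appendix.

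Several ideas have classical models. For positive definite unimodular lattices, the counterparts of sections \ref{short}--\ref{large} are the Conway--Thompson theorem \cite{MH} and Bannai's theorem on trivial automorphism groups \cite{Bn}. Both rest on the mass formula. We use no mass or volume formula, which is how the estimates become uniform in the field and in the group. Poisson summation enters as in Weil's approach to Siegel's theorems \cite{We}. The random step is a version of Kneser's neighbor construction, and its analysis is in the spirit of \cite{EM,GLM}.

\section{Notation and preliminaries}\label{prelim}

The letters $c,C$ denote positive absolute constants, which may change from line to line unless they are numbered. \emph{Large} means larger than an absolute constant. For $O=\Gamma\backslash X$ we have $r_x=\frac12\min_{\gamma\neq1}\dist(x,\gamma x)$.

\subsection{Euclidean lattices}
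Let $\Lambda$ be a lattice in a Euclidean space of dimension $\nu$. We denote its dual by $\Lambda^*$ and the length of a shortest non-zero vector by $\lambda(\Lambda)$. For a discrete set $B$, put $\theta_s(B)=\sum_{u\in B}e^{-\pi|u|^2/s^2}$. We use four facts. The first is Minkowski's theorem together with a packing bound, the second comes from Poisson summation, and the last two are due to Banaszczyk \cite[Lemma 1.5 and Theorem 2.1]{Ba}.
\begin{enumerate}
\item[(L1)] $\lambda(\Lambda)\leq\sqrt\nu\,(\det\Lambda)^{1/\nu}$, and a ball of radius $R$ contains at most $(1+2R/\lambda(\Lambda))^\nu$ points of $\Lambda$.
\item[(L2)] $\theta_s(\Lambda)=s^\nu\theta_{1/s}(\Lambda^*)/\det\Lambda$. Also $\theta_s(\Lambda+y)\leq\theta_s(\Lambda)$, and $\theta_{as}(\Lambda)\leq a^\nu\theta_s(\Lambda)$ for $a\geq1$.
\item[(L3)] The points of $\Lambda+y$ of length more than $s\sqrt\nu$ contribute at most $2^{-\nu}\theta_s(\Lambda)$ to $\theta_s(\Lambda+y)$.
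\item[(L4)] $\Lambda^*$ contains $\nu$ linearly independent vectors of length at most $\nu/\lambda(\Lambda)$.
\end{enumerate}

\subsection{Arithmetic groups}\label{groups}
Let $k$ be a totally real number field of degree $d$. Let $A$ be a central simple $k$-algebra of large degree $m$ with a $k$-linear involution $\sigma$, and let $\G=\mathrm{Aut}(A,\sigma)$. Over any field containing $k$, an element $\gamma$ of $\G$ is represented by an element $a$ of the algebra, unique up to scalars, such that $\mu(a)=\sigma(a)a$ is a non-zero scalar. Over an algebraic closure,
$$\hat\gamma=\pm a/\sqrt{\mu(a)}$$
is an orthogonal or symplectic $m\times m$ matrix. The \emph{rank} of $\gamma$ is
$$j(\gamma)=\min_z\rank(\hat\gamma-z),$$
the minimum being over scalars. It vanishes only for $\gamma=1$. We denote by $\Gt$ the simply connected cover of the identity component of $\G$. It maps to the group $\{\mu=1\}$.

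Assume that $\G(k_v)$ is non-compact for exactly one real place $v_0$, and let $X$ be the symmetric space of $\G(k_{v_0})$. Fix an $\mathcal O_k$-lattice in $A$. Let $\Gamma\subset\G(k)$ be its stabilizer, and let $K_v\subset\G(k_v)$ be the stabilizer of its completion at a finite place $v$. If $X$ is $\Hy^n$ (in which case $m=n+1$) or one of the spaces of Theorem \ref{C}, and has large dimension, then every arithmetic lattice in $\Isom(X)$ is conjugate to a finite index subgroup of such a $\Gamma$, with $k$ its field of definition \cite{Bo}, \cite[\S26]{KMRT}. Passing to a subgroup does not decrease $r_x$, so it is enough to study $\Gamma$.

Let $V$ be the simple $A$-module. Since $A$ has index at most two, $\dim_kV=\varepsilon m$ with $\varepsilon\in\{1,2\}$. Put
$$\nu=\dim_\Q V=\varepsilon md,\qquad V_v=V\otimes_kk_v,\qquad V_\infty=\textstyle\bigoplus_{v|\infty}V_v.$$
A base point $o\in X$ determines a positive involution of $A\otimes_\Q\R$ commuting with $\sigma$. We choose a Euclidean norm on $V_\infty$ for which this involution is the adjoint. For $\gamma\in\G(k\otimes\R)$, the matrix $\hat\gamma$ is unitary at the places other than $v_0$. At $v_0$ its singular values different from $1$ come in pairs $e^{\pm\tau_i}$ with $\tau_i>0$, and each occurs $\varepsilon$ times on $V_\infty$. We set
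$$\ell(\gamma)=\sum_i\tau_i.$$
If $X=\Hy^n$, then $\ell(\gamma)=\dist(o,\gamma o)$.

\subsection{The places above 3}
For $v|3$ we normalize the absolute value by $|3|=1/3$ and put $d_v=[k_v:\Q_3]$, so that $\sum_{v|3}d_v=d$.

\begin{lemma}\label{local}
Let $v|3$. There are integers $t\geq m/5$ and $f\in\{1,2,4\}$, a homomorphism $\SL_t\to\Gt$ over $k_v$, and coordinates $(Y,Z,z)$ on
$$V_v=M_{t\times f}(k_v)\oplus M_{t\times f}(k_v)\oplus V',\qquad\dim V'\leq C,$$
with the following properties.
\begin{enumerate}[(a)]
\item An element $h\in\SL_t$ acts by $(Y,Z,z)\mapsto(hY,(h^{\top})^{-1}Z,z)$.
\item There is an ultrametric norm on $V_v$, within a factor $9$ of the maximum norm, which every representative $a$ of an element of $K_v$ multiplies by $|\mu(a)|^{1/2}$.
\item If $u\in V$ is non-zero, then $\det(Y^{\top}Z)\neq0$ at $gu$ for almost all $g\in\Gt(k_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
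The module $V_v$ consists of one or two copies of a hermitian or skew-hermitian space over $\Delta$, where $\Delta$ is $k_v$ or the quaternion division algebra. In odd residue characteristic, the building of $\G$ is the set of self-dual norms on this space, and each such norm is split by a Witt decomposition \cite{BT}. The compact group $K_v$ fixes a point of the building, which gives the norm.

Rescale the isotropic basis vectors of the decomposition so that their norms lie in $[1/3,3]$. Put the anisotropic part, which has bounded dimension, and two hyperbolic planes into $V'$. Let $\SL_t$ act on the remaining $t$ planes. Every norm on $\Delta$ or $V'$ is within a factor $3$ of the maximum norm in some $k_v$-basis. This gives (a) and (b).

Over an algebraic closure, $u$ becomes an $\varepsilon$-tuple of independent vectors in the standard representation. By Witt's theorem, its orbit consists of all independent tuples with the same Gram matrix. Any $(Y,Z)$ with $\det(Y^\top Z)\neq0$ extends to such a tuple, because the two planes in $V'$ allow us to adjust the Gram matrix. So $\det(Y^\top Z)$, evaluated at $gu$, is a non-zero regular function on the connected group $\Gt$. This implies (c).
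\end{proof}

For $\gamma\in\G(k_v)$, let $\|\gamma\|_v$ be the maximum of $\|a\|/|\mu(a)|^{1/2}$ over the representatives $a$ of $\gamma$ and of $\gamma^{-1}$, where $\|a\|$ is the operator norm for the norm in (b). This function is submultiplicative and equals $1$ on $K_v$.

\subsection{Random points}\label{random}
Choose an $\mathcal O_k$-lattice $L\subset V$ such that each completion $L_v$ is preserved by the compact group of representatives $a$ of elements of $K_v$ with $\mu(a)=1$. This is automatic at almost all places. For $v|3$ we take for $L_v$ the unit ball of the norm in Lemma \ref{local}. Scale the Euclidean norm so that $\det L=1$.

Let $g$ be a random element of $\Gt(k)\backslash\Gt(\mathbb A_k)$, for the invariant probability measure. Write $\gamma^g=g^{-1}\gamma g$ and define
\begin{align*}
L_g&=\{g_\infty^{-1}u: u\in V,\ g_v^{-1}u\in L_v\text{ for all finite }v\}\subset V_\infty,\\
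\Gamma_g&=\{\gamma\in\G(k):\gamma^g\in K_v\text{ at all finite }v\}.
\end{align*}
The lattice $L_g$ has rank $\nu$ and determinant $1$. By strong approximation \cite[Theorem 7.12]{PR}, every coset has a representative whose finite components map into the groups $K_v$. For this representative $\Gamma_g=\Gamma$. The point $x=g_\infty o$ is uniformly distributed in $\Gamma\backslash X$, and $\dist(x,\gamma x)=\dist(o,\gamma^go)$.

\section{Short vectors}\label{short}

\begin{prop}\label{good}
There is an absolute constant $c_1\in(0,1)$ such that, with probability at least $1-2e^{-2\nu}$,
$$\lambda(L_g)\geq c_1\sqrt\nu\qquad\text{and}\qquad\lambda(L_g^*)\geq c_1\sqrt\nu.$$
\end{prop}

We call $g$ \emph{good} if these two inequalities hold. For the proof, consider
$$F(s)=\E\,\theta_s(L_g)-1,\qquad F^*(s)=\E\,\theta_s(L_g^*)-1.$$
By Weil's criterion \cite{We}, the theta integral in one vector variable converges when the dimension of the underlying form exceeds its Witt index by more than two. This holds as $m$ is large, so $F$ is finite. By (L2),
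\begin{equation}\label{poisson}
1+F(s)=s^\nu\bigl(1+F^*(1/s)\bigr).
\end{equation}
Both functions are continuous and increase from $0$ to $\infty$. The next lemma shows that they increase quickly.

\begin{lemma}\label{scaling}
For $s>0$ and $T\geq1$ we have $F(Ts)\geq(cT)^{3\nu/4}F(s)$, and likewise for $F^*$.
\end{lemma}

\begin{proof}
Put $V_3=\prod_{v|3}V_v$ and $L_3=\prod_{v|3}L_v$. For a Borel set $B\subset V_3$ let
$$\omega(B)=\E\sum_u e^{-\pi|g_\infty^{-1}u|^2/s^2},$$
where $u$ runs over the non-zero vectors of $V$ with $(g_v^{-1}u)_{v|3}\in B$ and $g_v^{-1}u\in L_v$ at the other finite places. If $T$ is a power of $3$, then $\omega(T^{-1}L_3)=F(Ts)$. So $\omega$ is a Radon measure. It is invariant under $\prod_{v|3}\SL_t(k_v)$, since the law of $g$ is right invariant. By Lemma \ref{local}(c), it is carried by the set where all the matrices $Q=Y^\top Z$ are invertible.

At each place, this set is the product of the homogeneous space $\{Y^\top Z=1\}$ with the space of parameters $(Q,z)$. Hence $\omega$ is an integral of products of invariant measures on the orbits $\{Y^\top Z=Q\}\times\{z\}$. The invariant measure on such an orbit is $dY\,dZ/dQ$. For fixed $Y$ it induces a Haar measure on an affine space of matrices $Z$, of dimension $f(t-f)$. The same holds with $Y$ and $Z$ exchanged.

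An ultrametric ball meets an affine space in the empty set or in a ball of the same radius. So multiplying the bound on the entries of $Z$ by a power $T\geq1$ of $3$ multiplies the measure by at least $T^{f(t-f)d_v}$. Do this for $Z$ and then for $Y$, at every place. If $B$ is a product of balls around $0$ for the maximum norms, we get
$$\omega(T^{-1}B)\geq T^{\sum_v2f(t-f)d_v}\,\omega(B)\geq T^{\nu-Cd}\,\omega(B)\geq T^{3\nu/4}\,\omega(B).$$
We can choose $B$ with $81B\subset L_3\subset B$. This gives $F(Ts)\geq(T/81)^{3\nu/4}F(s)$ for powers $T\geq81$ of $3$. The general case follows by monotonicity.

The dual $\mathrm{Hom}_\Q(V,\Q)$ is isomorphic to $V$ as a representation of $\Gt$. In the dual coordinates $Y$ and $Z$ exchange roles, and the dual of $L_v$ is again within a factor $9$ of a ball. So the same proof applies to $F^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
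Let $s_0$ be the smallest number at which $F$ or $F^*$ equals $1$. By symmetry, assume $F(s_0)=1$ and $F^*(s_0)\leq1$. If $s_0\leq1$, Lemma \ref{scaling} and \eqref{poisson} give
$$(cs_0^{-2})^{3\nu/4}\leq F(1/s_0)\leq2s_0^{-\nu}.$$
Thus $s_0$ is bounded below by a positive absolute constant. By Lemma \ref{scaling} again, there is an absolute $c_1\in(0,1)$ such that $F(c_1)$ and $F^*(c_1)$ are at most $e^{-(\pi+2)\nu}$. A non-zero vector of length less than $c_1\sqrt\nu$ contributes at least $e^{-\pi\nu}$ to $\theta_{c_1}$. We conclude by Markov's inequality.
\end{proof}

\section{Isometries of small rank}\label{small}

Put $c_2=c_1^2/2$.

\begin{prop}\label{smallrank}
Let $g$ be good and let $\gamma\in\Gamma_g$ have rank $j$, with $1\leq j<m/2$. Then
$$\ell(\gamma^g)\geq jd\log(c_2m/j).$$
\end{prop}

\begin{proof}
Let $a\in A$ represent $\gamma$. It has exactly one eigenvalue of multiplicity more than $m/2$. This eigenvalue lies in $k$, and we scale $a$ to make it $1$. The map $z\mapsto\mu(a)/z$ permutes the eigenvalues with their multiplicities, so $\mu(a)=1$. Therefore $a'=g_\infty^{-1}ag_\infty$ preserves $L_g$.

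The endomorphism $D=a'-1$ of $L_g$ has rank $r=\varepsilon jd$. Let $\Pi$ be the product of its non-zero singular values. The orthogonal projection of $L_g$ to $(\ker D)^\perp$ is dual to $L_g^*\cap(\ker D)^\perp$, and $D$ maps it bijectively onto $DL_g$. Applying (L1) to two lattices of rank $r$, we find
$$\Pi=\det(DL_g)\cdot\det\bigl(L_g^*\cap(\ker D)^\perp\bigr)\geq(c_1^2\nu/r)^r=(c_1^2m/j)^r.$$
On the other hand, $|Du|^2\leq2|u|^2+2|a'u|^2$. By the min-max principle, the $i$-th singular value of $D$ is at most $2\max(1,s_i)$, where $s_i$ is the $i$-th singular value of $a'$. So $\Pi\leq2^re^{\varepsilon\ell(\gamma^g)}$. Comparing the two bounds gives the result.
\end{proof}

\section{Isometries of large rank}\label{large}

Put $\kappa=c_2/3$. This section is devoted to the following statement.

\begin{prop}\label{largerank}
The probability that $\Gamma_g$ contains an element $\gamma$ with $j(\gamma)>\kappa m$ and $\ell(\gamma^g)\leq md$ is at most $3e^{-2\nu}$.
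\end{prop}

We will allow bounded denominators at $3$ and prove two estimates. At a good point there are at most $e^{C_1m^2d}$ elements to consider, where $C_1$ does not depend on the denominators. A random step of size $N$ at $3$ gains a factor $N^{-cm^2d}$ for each of them. We then take $N$ large.

\subsection{Counting endomorphisms}

\begin{lemma}\label{endo}
Let $S\geq1$, let $m$ be sufficiently large in terms of $S$, and let $g$ be good. There are at most $e^{m^2d}$ linear maps of $V_\infty$ that commute with $k$, send $L_g$ into itself and have operator norm at most $S$.
\end{lemma}

\begin{proof}
We show that such a map is determined by its values on $O(m/\log m)$ short vectors of $\Lambda=L_g$, with an implied constant depending on $S$.

Put $s=3/c_1$ and choose $u\in\Lambda$ with probability proportional to $e^{-\pi|u|^2/s^2}$. By Poisson summation,
$$\phi(\xi):=\E\,e^{2\pi i\,\xi\cdot u}=\theta_{1/s}(\Lambda^*+\xi)/\theta_{1/s}(\Lambda^*).$$
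If $|\xi|\leq\sqrt\nu/s$, all points of $\Lambda^*+\xi$ other than $\xi$ have length at least $2\sqrt\nu/s$. So (L3) gives $\phi(\xi)\leq e^{-\pi s^2|\xi|^2}+2^{-\nu}$.

Let $E$ be a subspace of dimension $d$, and let $\xi\in E$ be Gaussian with density proportional to $e^{-\pi s^2|\xi|^2/\sqrt m}$. The average of $e^{2\pi i\,\xi\cdot u}$ over $\xi$ is positive, and equals $1$ if $u\perp E$. Hence
$$\Pb(u\perp E)\leq\E\,\phi(\xi)\leq(1+\sqrt m)^{-d/2}+2^{-\nu}+2^{d/2}e^{-\pi\nu/(2\sqrt m)},$$
where the last term bounds $\Pb(|\xi|>\sqrt\nu/s)$. Now condition on $|u|\leq s\sqrt\nu$, which has probability at least $1/2$ by (L3). For large $m$ we get $\Pb(u\perp E)\leq m^{-d/5}$.

The field $k$ acts on $V_\infty$ by self-adjoint maps preserving $\Lambda\otimes\Q$, so it preserves $\Lambda^*\otimes\Q$. For non-zero $w\in\Lambda^*$, the real span $E_w$ of $kw$ therefore has dimension $d$. By (L1), at most $(CS)^\nu$ such $w$ have length at most $2S\sqrt\nu/c_1$. Taking independent samples, we find $u_1,\dots,u_J\in\Lambda$ of length at most $s\sqrt\nu$, with
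$$J\leq C m\log(CS)/\log m,$$
such that none of these spaces $E_w$ is orthogonal to all the $u_i$.

Suppose two of our maps agree on the $u_i$, and let $D$ be their difference. If $y\in\Lambda^*$ and $|y|\leq\sqrt\nu/c_1$, then $w=D^\top y$ lies in $\Lambda^*$, has length at most $2S\sqrt\nu/c_1$, and $kw$ is orthogonal to all the $u_i$. So $w=0$. These vectors $y$ span $V_\infty$ by (L4), hence $D=0$.

By (L1), each $u_i$ has at most $(CS)^\nu$ possible images. The number of maps is thus at most
$$(CS)^{\nu J}\leq\exp\bigl(Cm^2d\log^2(CS)/\log m\bigr).\qedhere$$
\end{proof}

\subsection{Counting isometries with denominators}
For a power $T\geq1$ of $3$, let $\Sigma_T(g)$ be the set of $\gamma\in\G(k)$ such that
$$\ell(\gamma^g)\leq md,\qquad\|\gamma^g\|_v\leq T\ \text{ for }v|3,\qquad\gamma^g\in K_v\ \text{ at the other finite places}.$$

\begin{lemma}\label{count}
There is an absolute constant $C_1$ such that $|\Sigma_T(g)|\leq e^{C_1m^2d}$ whenever $g$ is good and $m$ is sufficiently large in terms of $T$.
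\end{lemma}

\begin{proof}
We subdivide $\Sigma_T(g)$ twice and then apply Lemma \ref{endo}. In this proof $\hat\gamma\in\GL_m(\mathbb C)$ is the matrix of $\gamma^g$ at $v_0$.

Let $W$ be the set of $y\in\GL_m(\mathbb C)$ with $\|y\|,\|y^{-1}\|\leq e$. All the sets $\hat\gamma W$ lie in the set $W'$ of matrices whose singular values $e^{z_1},\dots,e^{z_m}$ satisfy $\sum|z_i|\leq3md$. In the variables $z_i$, Haar measure has density $\prod_{i<l}\sinh^2(z_i-z_l)$. On $W'$ this is at most $e^{6m^2d}$. On the box $\frac{2i-1}{2m}\leq z_i\leq\frac{2i}{2m}$, which lies in $W$, it is at least $\prod_{i\neq l}\frac{|i-l|}{2m}\geq e^{-Cm^2}$. Hence $\vol(W')\leq e^{Cm^2d}\vol(W)$. A maximal disjoint family of sets $\hat\gamma W$ now gives a partition of $\Sigma_T(g)$ into at most $e^{Cm^2d}$ parts, such that $\|\hat\delta\|\leq e^4$ whenever $\delta=\gamma^{-1}\gamma'$ with $\gamma,\gamma'$ in the same part. This constant $C$ does not depend on $T$.

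Fix a part. The multiplier $\mu$ induces a homomorphism $\G(k)\to k^\times/(k^\times)^2$, and we bound the number of classes it takes on the part. Let $\delta$ be as above, with representative $a\in A$, and put
$$\beta=(\tr\hat\delta)^2=\mathrm{Trd}(a)^2/\mu(a)\in k.$$
At a finite place not above $3$, the element $\delta$ lies in a compact group, so the ratios of the eigenvalues of $\hat\delta$ are units. The set of eigenvalues is closed under inversion, so the eigenvalues themselves are units. At $v|3$ they have absolute value at most $T^2$. Thus $T^4\beta$ is an algebraic integer whose conjugates are bounded by $e^8T^4m^2$. Two distinct integers of $k$ differ by at least $1$ at some real place, so $\beta$ takes at most $B=(CT^4m^2)^d$ values. If $\beta\neq0$, it determines the class of $\delta$.

Pick one element of the part in each class that occurs. For each of these $\gamma$, at most $B$ of the chosen $\gamma'$ satisfy $\tr(\hat\gamma^{-1}\hat\gamma')\neq0$. So we can keep a proportion at least $1/B$ of them for which all these traces vanish when $\gamma\neq\gamma'$. The corresponding matrices are linearly independent. Therefore at most $m^2B$ classes occur.

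Finally, suppose $\gamma$ and $\gamma'$ lie in the same part and the same class. Then $\delta$ has a representative $a$ with $\mu(a)=1$. The map $T^2g_\infty^{-1}ag_\infty$ sends $L_g$ into itself and has norm at most $e^4T^2$. Given $\gamma$, Lemma \ref{endo} leaves at most $e^{m^2d}$ choices for $\gamma'$. Since $m^2B\leq e^{m^2d}$ for $m$ sufficiently large in terms of $T$, the lemma follows.
\end{proof}

\subsection{A random step}
Put $b=2\lfloor\kappa m/20\rfloor$, so that $cm\leq b\leq m/60$. For $v|3$, consider the subgroup $\SL_{8b}\subset\SL_t$ acting on the first $8b$ rows, and let $V_v^0\subset V_v$ be its fixed space. For $a\in A\otimes_kk_v$, define a linear map
$$P_v(a):V_v^0\longrightarrow k_v^{8b}$$
by sending $u$ to the first $8b$ entries of the first column of the $Y$-coordinate of $au$. Then
\begin{equation}\label{equiv}
P_v(hah^{-1})=hP_v(a)\qquad\text{for }h\in\SL_{8b}(k_v).
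\end{equation}
For a matrix $P$, let $[P]$ be the largest absolute value of its $b\times b$ minors. If $a_v$ represents $\gamma^g$ at $v$, we set
$$\Phi(\gamma,g)=\prod_{v|3}\Bigl(|\mu(a_v)|^{-b/2}\,[P_v(a_v)]\Bigr)^{d_v}.$$
This does not depend on the representatives.

\begin{lemma}\label{generic}
If $j(\gamma)\geq2b$, then $\Phi(\gamma,g)>0$ for almost all $g\in\Gt(\mathbb A_k)$.
\end{lemma}

\begin{proof}
It is enough to find, over an algebraic closure of $k_v$, one $\Gt$-conjugate of $\hat\gamma$ at which $P_v$ has rank at least $b$. Let $U$ be the standard representation, with form $\langle\ ,\ \rangle$.

There are $u_1,\dots,u_b\in U$ such that the $2b$ vectors $u_i,\hat\gamma u_i$ are independent. Otherwise a maximal such family would span a space $E$ of dimension less than $2b$, with $\hat\gamma u\in\mathrm{span}(E,u)$ for all $u\notin E$. Then $\hat\gamma$ would induce a scalar on $U/E$, and $j(\gamma)<2b$. Since $b$ is even, a generic choice of the $u_i$ also spans a non-degenerate subspace.

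Choose $w_1,\dots,w_b$ with $\langle w_i,u_l\rangle=0$ and $\langle w_i,\hat\gamma u_l\rangle=\delta_{il}$. The orthogonal complement of the $3b$ vectors $u_i,\hat\gamma u_i,w_i$ contains a non-degenerate subspace of dimension at least $m-6b\geq2b$. So it contains $b$ vectors whose Gram matrix is opposite to that of the $w_i$. Adding them to the $w_i$, we may assume that the $w_i$ span a totally isotropic subspace.

On a suitable copy of $U$ in the scalar extension of $V_v$, the $8b$ coordinates defining $P_v$ give a non-zero equivariant map to the standard representation of $\SL_{8b}$. That representation is irreducible and not self-dual. So these coordinates are the pairings with a basis of a totally isotropic subspace $U'$, orthogonal to the fixed space $U^0$ of $\SL_{8b}$. The space $U^0$ is non-degenerate, of dimension at least $m-32b\geq b$. By Witt's theorem, some isometry takes the $u_i$ into $U^0$ and the $w_i$ into $U'$. We can give it determinant $1$ by composing with a reflection fixing these vectors, if necessary. Conjugation by this isometry gives the required element.
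\end{proof}

Let $N\geq1$ be a power of $3$. Define a random element $h=(h_v)_{v|3}$ of $\prod_{v|3}\SL_{8b}(k_v)$ by
$$h_v=y_v\begin{pmatrix}N^{-1}I_{4b}&0\\0&NI_{4b}\end{pmatrix}y_v^{-1},$$
where the $y_v$ are independent and uniform in $\GL_{8b}(\mathcal O_v)$. Note that $h$ and $h^{-1}$ have the same law, and that $\|h_v\|_v\leq81N$ by Lemma \ref{local}.

\begin{lemma}\label{step}
Fix $\gamma$ and $g$ with $\Phi(\gamma,g)>0$. Then
$$\Pb\bigl(\Phi(\gamma,gh)\leq\Phi(\gamma,g)\bigr)\leq\eta:=\bigl(2^{b+1}N^{-2b^2}\bigr)^d.$$
\end{lemma}

\begin{proof}
By \eqref{equiv} and the symmetry of the law of $h$, we have to compare $[h_vP]$ with $[P]$, for $P=P_v(a_v)$. Take $b$ columns of $P$ containing a largest minor. They form a matrix $P_1P_2$, where $P_2$ is square with $|\det P_2|=[P]$, and $P_1$ is \emph{primitive}, that is, integral with $[P_1]=1$. The matrix $y_v^{-1}P_1$ is uniform among primitive matrices. If $M_v$ is its upper half, then
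$$[h_vP]\geq N^b\,[M_v]\,[P].$$

Let $q$ be the size of the residue field. For a uniform $M\in M_{4b\times b}(\mathcal O_v)$, the number $[M]$ is the product of the distances from each column to the span of the previous ones. Given the previous columns, the $d_v$-th power of this distance is at most $q^{-l}$ with probability at most $q^{-3bl}$, for each integer $l\geq0$. Hence
$$\E\,[M]^{-2bd_v}\leq\Bigl(\sum_{l\geq0}q^{-bl}\Bigr)^b\leq2^b.$$
A uniform integral $8b\times b$ matrix is primitive with probability at least $1/2$, so $\E\,[M_v]^{-2bd_v}\leq2^{b+1}$. The event in the statement forces $\prod_v[M_v]^{d_v}\leq N^{-bd}$. There are at most $d$ places above $3$, and the lemma follows from independence and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{largerank}]
Since $b\geq cm$, we can fix an absolute $N$ such that $\eta\leq e^{-(C_1+1)m^2d}$. Put $T=(81N)^2$, and take $m$ large enough for Lemma \ref{count}. Choose $g$ and $h$ independently. Let $\mathcal E$ be the event that some $\gamma\in\Sigma_T(gh)$ satisfies
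$$\Phi(\gamma,g)<\Phi(\gamma,gh).$$
It depends only on $h$ and on the coset of $g$. We estimate its probability in two ways.

Let $\mathcal T$ be the event in the proposition. Fix $g\in\mathcal T$ and an element $\gamma$ that witnesses it. Then $\gamma\in\Sigma_T(gh)$ for every $h$. By Lemma \ref{generic} and the countability of $\G(k)$, we have $\Phi(\gamma,g)>0$ unless $g$ lies in a null set. So Lemma \ref{step} gives
$$\Pb(\mathcal E)\geq(1-\eta)\,\Pb(\mathcal T).$$

On the other hand, $g'=gh$ is uniformly distributed and independent of $h$. Fix a good $g'$. The event $\mathcal E$ requires $\Phi(\gamma,g'h^{-1})<\Phi(\gamma,g')$ for some $\gamma\in\Sigma_T(g')$. For each $\gamma$ this has probability at most $\eta$, by Lemma \ref{step}. By Lemma \ref{count} and Proposition \ref{good},
$$\Pb(\mathcal E)\leq2e^{-2\nu}+e^{C_1m^2d}\eta\leq2e^{-2\nu}+e^{-m^2d}.$$
For large $m$ the two estimates give $\Pb(\mathcal T)\leq3e^{-2\nu}$.
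\end{proof}

\section{An orbifold without large embedded balls}\label{upper}

In this section $m=n+1$ and $L=\Z^m$, with the form $q(u)=\langle u,u\rangle=-u_0^2+u_1^2+\dots+u_n^2$. Let $O_n$ be the quotient of $\Hy^n$ by $\mathrm O(L)/\{\pm1\}$.

\begin{prop}\label{example}
For large $n$ we have $r(O_n)\leq\frac12\log n+2\log\log n+C$.
\end{prop}

We use the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}: if all sublattices of a Euclidean lattice $\Lambda$ of rank $m$ have determinant at least $1$, then $\theta_{1/t}(\Lambda)\leq\frac32$ for $t=10(\log m+2)$.

\begin{proof}
Fix $x$ with $q(x)=-1$, and give $\R^m$ the Euclidean norm $|u|^2=q(u)+2\langle u,x\rangle^2$. The reflection in $x$ is a Euclidean isometry that takes $L$ to its Euclidean dual.

\smallskip\noindent\emph{First case: there is a primitive isotropic $u\in L$ with $|u|<1$.} The lattice $(L\cap u^\perp)/\Z u$ is positive definite and unimodular. By (L1) there is $w\in2L$ with $\langle u,w\rangle=0$ and $0<q(w)\leq4n$. The transvection
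$$\gamma y=y+\langle y,u\rangle w-\langle y,w\rangle u-\tfrac12q(w)\langle y,u\rangle u$$
belongs to $\mathrm O(L)$, and $\cosh\dist(x,\gamma x)=1+\frac12q(w)\langle u,x\rangle^2\leq n+1$. So $r_x\leq\frac12\log n+C$.

\smallskip\noindent\emph{Second case: there is no such vector.} Then every sublattice of $L$ has Euclidean determinant at least $1$. If $q$ is non-degenerate on it, this holds because the Euclidean Gram determinant is at least the absolute value of the Gram determinant of $q$. Otherwise the radical is generated by an isotropic $u$ with $|u|\geq1$. Complete $u$ to a basis and project the other basis vectors along $u$ to its Euclidean orthogonal complement. This does not change their Gram matrix for $q$, which is non-degenerate, and the same argument applies. By \cite{RS} and (L2), for all $r>0$,
\begin{equation}\label{rm}
\theta_r(L)\leq\tfrac32\max(1,rt)^m\qquad\text{and}\qquad\theta_r(L)\leq\tfrac32\max(r,t)^m.
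\end{equation}

We now find a short solution of $q(u)=1$ by the circle method. Write $\ee(z)=e^{2\pi iz}$ and put
$$s=4t^2,\quad R=s\sqrt{n/2\pi},\quad f(u)=s^{-m}e^{-\pi|u-Rx|^2/s^2},\quad S(\alpha)=\sum_{u\in L}f(u)\ee(\alpha q(u)).$$

Suppose $\alpha$ is at distance more than $s^{-2}$ from $\frac12\Z$. Expand $|S(\alpha)|^2$ as a sum over pairs $(w+u,w)$ and apply Poisson summation in $w$. This gives
$$|S(\alpha)|^2\leq(\sqrt2s)^{-m}\sum_{u,y\in L}\exp\Bigl(-\frac\pi2\bigl(s^{-2}|u|^2+s^2|y-2\alpha u|^2\bigr)\Bigr).$$
The binary form $s^{-2}z_1^2+s^2(z_2-2\alpha z_1)^2$ has determinant $1$. Its minimum $a^2$ on $\Z^2\setminus\{0\}$ is at most $2$, and at least $4/s^2$ by the assumption on $\alpha$. It is $\SL_2(\Z)$-equivalent to $a^2(z_1+\zeta z_2)^2+a^{-2}z_2^2$ for some real $\zeta$. Make the same substitution in $(u,y)$, and put $r=\sqrt2/a\in[1,s/\sqrt2]$. By (L2) and \eqref{rm}, the double sum is at most
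$$\theta_r(L)\,\theta_{2/r}(L)\leq\tfrac94\max(r,2t^2)^m\leq\tfrac94(s/\sqrt2)^m.$$
Thus $|S(\alpha)|\leq\frac32\cdot2^{-m/2}$.

Suppose next that $\alpha=\alpha_0+\beta$, with $\alpha_0\in\{0,\frac12\}$ and $|\beta|\leq s^{-2}$. For $\chi=(1,\dots,1)$ we have $q(u)\equiv\langle u,\chi\rangle\bmod2$. So Poisson summation gives
$$S(\alpha)=\sum_{y\in L+\alpha_0\chi}I(\beta,y),\qquad I(\beta,y)=\int_{\R^m}f(u)\,\ee\bigl(\beta q(u)-\langle u,y\rangle\bigr)\,du.$$
With $D=1+4\beta^2s^4\leq5$, this Gaussian integral satisfies
$$|I(\beta,y)|=D^{-m/4}e^{-\pi s^2|y-2\beta Rx|^2/D}.$$
We claim that the terms with $y\neq0$ contribute $O(e^{-cs^2})$. These $y$ lie in $\frac12L$, so $|y|\geq\frac12$. If $|2\beta R|\leq\frac14$, their contribution is at most
$$\sum_{w\in L\setminus\{0\}}e^{-\pi s^2|w|^2/80}\leq e^{-\pi(s^2/80-t^2)}\,\theta_{1/t}(L).$$
If $|2\beta R|>\frac14$, then $D\geq1+\pi s^2/(8n)$, and their contribution is at most $D^{-m/4}\theta_{\sqrt5/s}(L)\leq\frac32e^{-cs^2}$. This proves the claim.

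The integral of $|I(\beta,0)|$ over $|\beta|>s^{-2}$ is exponentially small in $m$. Altogether,
$$\sum_{u\in L,\ q(u)=1}f(u)=\int_0^1S(\alpha)\ee(-\alpha)\,d\alpha=\int_\R I(\beta,0)\ee(-\beta)\,d\beta+O(e^{-cs^2}).$$
The last integral is the density at $1$ of $q(u)$ when $u$ has density $f$. This random variable is $\frac{s^2}{2\pi}\bigl(\xi_1^2+\dots+\xi_n^2-(\sqrt n+\xi_0)^2\bigr)$, with independent standard Gaussians $\xi_i$. The density of $\xi_1^2+\dots+\xi_n^2$ is at least $c/\sqrt n$ within $3\sqrt n$ of $n$. Restricting to $|\xi_0|\leq1$, we see that the integral is at least $c/(s^2\sqrt n)$. This dominates the error term, as $s^2\geq\log^4n$.

By (L3) and \eqref{rm}, the vectors with $|u-Rx|>s\sqrt m$ contribute at most $\frac32\cdot2^{-m}$ to the sum. So there is $u\in L$ with $q(u)=1$ and $|\langle u,x\rangle|\leq|u|\leq2s\sqrt m$. The reflection in $u$ belongs to $\mathrm O(L)$, and its mirror is at distance $\arcsinh|\langle u,x\rangle|$ from $x$. Hence
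$$r_x\leq\arcsinh(2s\sqrt m)\leq\tfrac12\log n+2\log\log n+C.\qedhere$$
\end{proof}

\section{The smallest maximum injectivity radius}\label{final}

Propositions \ref{good}, \ref{smallrank} and \ref{largerank} combine into the following statement, since $5e^{-2\nu}\leq e^{-md}$ for large $m$.

\begin{theor}\label{main}
Let $m$ be large. With probability at least $1-e^{-md}$, every $\gamma\in\Gamma_g\setminus\{1\}$ of rank $j$ satisfies
$$\ell(\gamma^g)\geq\begin{cases}jd\log(c_2m/j)&\text{if }j\leq\kappa m,\\ md&\text{if }j>\kappa m.\end{cases}$$
\end{theor}

\begin{proof}[Proof of Theorem \ref{A}]
By adjusting $c$ and $C$ we may assume that $n$ is large. The function $j\log(c_2m/j)$ increases on $[1,\kappa m]$, so both bounds in Theorem \ref{main} are at least $d\log(c_2m)$. By section \ref{random}, $\ell(\gamma^g)=\dist(x,\gamma x)$ for a uniformly distributed point $x$ of $\Gamma\backslash\Hy^n$. This proves the first statement for $\Gamma$, hence for its finite index subgroups, and it gives the lower bound on $\rho_n$. The upper bound is Proposition \ref{example}.
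\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The group $\Isom(M)$ is finite, so $O=M/\Isom(M)$ is an arithmetic orbifold. The open balls of radius $\rho$ around the points $\varphi(x)$ are embedded and pairwise disjoint exactly when the injectivity radius of $O$ at the image of $x$ is at least $\rho$. So the first statement follows from Theorem \ref{A}. If $M$ is a finite regular manifold cover of $O_n$, then $O_n$ covers $O$ and $r(O)\leq r(O_n)$. By Proposition \ref{example}, the factor $\frac12$ is optimal.
\end{proof}

\section*{Appendix}
Here we apply Theorem \ref{main} to the other symmetric spaces.

\begin{proof}[Proof of Theorem \ref{C}]
Every lattice in $\Isom(X)$ is arithmetic, by Margulis \cite{Ma} in higher rank and by Corlette \cite{Co} and Gromov and Schoen \cite{GS} for quaternionic hyperbolic space. So we are in the setting of section \ref{groups}, with $\dim X\leq m^2$.

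On a maximal flat through $o$, the metric is a multiple of $\sum\tau_i^2$. Each standard coordinate of the flat occurs at most twice among the $\tau_i$, and the roots have the form $\pm\tau_i$, $\pm2\tau_i$ or $\pm\tau_i\pm\tau_l$. The smallest sectional curvature is minus the squared length of a longest root. With our normalization, it follows that
$$\dist(o,\gamma o)\geq c\Bigl(\sum\tau_i^2\Bigr)^{1/2}.$$

Consider a point at which the conclusion of Theorem \ref{main} holds, and an element $\gamma\neq1$ of rank $j$. If $j\leq\kappa m$, then $\pm\hat\gamma$ fixes a subspace of codimension $j$ pointwise, so it has at most $j$ singular values larger than $1$. By the Cauchy--Schwarz inequality,
$$\dist(x,\gamma x)\geq c\,\ell(\gamma^g)/\sqrt j\geq c\sqrt j\log(c_2m/j).$$
The minimum of the right hand side on $[1,\kappa m]$ is attained at an endpoint, so it is at least $c\log m$. If $j>\kappa m$, then $\dist(x,\gamma x)\geq c\,\ell(\gamma^g)/\sqrt m\geq c\sqrt m$. Hence $r_x\geq c\log\dim X$ outside a proportion $e^{-m}\leq e^{-\sqrt{\dim X}}$ of the volume.
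\end{proof}

\end{document}
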